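\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tok}{\mathsf{tok}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\bit}{\mathsf{bit}}
\newcommand{\pot}{\mathsf{pot}}
\newcommand{\poly}{\mathrm{poly}}

\title{Lower Bounds for Adaptive Testing of Monotonicity and Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monotonicity of a function on a known $N$-element poset can be tested with $O(\sqrt N)$ queries for constant distance, and some posets force nonadaptive testers to make $N^{\Omega(1/\log\log N)}$ queries (Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld, and Samorodnitsky; 2002). For general testers, which are adaptive and have two-sided error, the best lower bound has remained $\Omega(\log N)$. In particular, it was open whether polylogarithmically many queries suffice on every poset.

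We show that they do not. We construct posets on which every tester makes $2^{\Omega(\log^{1/3}N)}$ queries for a constant distance parameter. For Boolean functions, we prove a lower bound of $2^{\Omega(\log^{1/5}N)}$ for every constant distance below $1/2$. This bound also applies to testing whether an assignment satisfies a fixed 2CNF formula.

As an application, we show that for every $n\ge3$, testing convexity of functions $F:[n]^d\to\R$ requires $2^{d^{\Omega(1)}}$ adaptive queries. This rules out testers that are polynomial in the dimension, a possibility left open by Belovs, Blais, and Bommireddi (2020).
\end{abstract}

\section{Introduction}

Monotonicity is among the most studied properties in sublinear algorithms. A tester for it knows a poset $P$ with $N$ elements and has query access to a function $f:P\to\R$. It must accept if $f$ is monotone, and reject if $\epsilon N$ values must be changed to make $f$ monotone. On the line and on hypergrids, the complexity for small constant $\epsilon$ is $\Theta(\log N)$~\cite{EKKRV00,Fis04,CS13,CS14}. Fischer, Lehman, Newman, Raskhodnikova, Rubinfeld, and Samorodnitsky~\cite{FLNRRS02} studied arbitrary posets. They gave an $O(\sqrt{N/\epsilon})$-query tester, showed that the Boolean case is equivalent to testing assignments of a 2CNF formula, and used Ruzsa--Szemer\'edi graphs to prove a lower bound of $N^{\Omega(1/\log\log N)}$ for nonadaptive testers. Recently, Yoshida~\cite{Yos26} obtained polynomial nonadaptive lower bounds for real-valued functions.

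Much less is known about general testers, which may be adaptive and may err on both sides. The hard instances of~\cite{FLNRRS02} hide an induced matching that is taken from a short list, and a few samples reveal which one it is. To our knowledge, no poset was known to be harder for general testers than the line, where the bound is $\Omega(\log N)$~\cite{Fis04}. This leaves a basic question: \emph{can monotonicity be tested on every poset with $\poly(\log N)$ queries?} We answer it in the negative.

\smallskip
\textit{\textbf{Lower Bound for Monotonicity Testing:}}
We construct posets of height two on which every tester needs $2^{\Omega(\log^{1/3}N)}$ queries. Our starting point is the lower bound of Newman and Varma~\cite{NV21} for nonadaptive estimation of the longest increasing subsequence (LIS). Their two input distributions differ only in how the two halves of a hidden block are correlated. We use the same device, with blocks that stay hidden from adaptive algorithms.

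\smallskip
\textit{\textbf{Boolean Functions and 2CNF Formulas:}}
We extend the result, with a smaller exponent, to Boolean functions and to every constant $\epsilon<1/2$. Hence some 2CNF properties cannot be tested with polylogarithmically many queries. For 3CNF properties, a linear lower bound is due to Ben-Sasson, Harsha, and Raskhodnikova~\cite{BHR05}.

\smallskip
\textit{\textbf{Convexity in High Dimensions:}}
Convexity testing was introduced by Parnas, Ron, and Rubinfeld~\cite{PRR03}. On $[n]^d$, Belovs, Blais, and Bommireddi~\cite{BBB20} proved a nonadaptive lower bound of $\Omega((n/d)^{d/2})$. The adaptive lower bound that they derive from it is $\Omega(d\log n)$. Their Open Problem~2 asks whether $2^{\Omega(d)}$ queries are necessary, and they point out that even a polynomial dependence on $d$ had not been excluded. We exclude it by a reduction from monotonicity testing on posets.

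\subsection{Results and Overview of Techniques}

We now state the three theorems and outline their proofs. All of them hold for adaptive testers with two-sided error.

\subsubsection{Lower bound for monotonicity testing on posets}

\begin{theorem}\label{thm:main}
For every sufficiently large $N$, there is an $N$-element poset of height two on which every $2^{-13}$-tester for monotonicity makes $2^{\Omega(\log^{1/3}N)}$ queries. This holds even for functions with a range of size $O(\log^{1/3}N)$.
\end{theorem}

In the construction of~\cite{NV21}, an array is cut into blocks, and each half of a block has type $0$ or $1$. One distribution uses $00$- and $11$-blocks, and the other uses $01$- and $10$-blocks. A single half looks the same in both cases, so an algorithm must learn the types of both halves of one block. The blocks are hidden by a random choice of scales, and adaptivity overcomes this~\cite{SS17}. A related pairing of values along a hidden matching appears in~\cite{FLNRRS02}.

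Our blocks are hidden by exponentially many random bits. The elements of the poset are, essentially, strings of length $w^2$ over an alphabet of size $2^{O(w)}$, arranged in a lower and an upper side. An edge between the sides rewrites $w$ letters according to a fixed permutation. We color every (position, letter) pair with a random bit and let $h$ count the ones in a string. Along an edge, $h$ drops by at most $w$. We call the edge \emph{tight} if it drops by exactly $w$. The function that equals $h$ on the lower side and $h+w$ on the upper side is monotone, and it has slack on every edge that is not tight. The blocks are the components formed by tight edges, and the halves of a block are its lower and upper vertices. We use the slack to write a bit on each half.

A constant fraction of the vertices lie on tight edges, since a drop of $w$ is within the normal fluctuation of $h$. Nevertheless, tight edges are hard to find. An algorithm can choose $w$ old letters of color $1$, but it then has little control over the $w$ new ones. To prove this we borrow the argument of Yamakawa and Zhandry~\cite{YZ22} that, in a list-recoverable code, it is hard to find a codeword whose symbols all have prescribed values under a random oracle. A branching argument then handles longer paths inside a block.

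\subsubsection{Boolean functions}

\begin{theorem}\label{thm:boolean}
For every constant $\epsilon\in(0,1/2)$ and every sufficiently large $N$, there is an $N$-element poset on which every $\epsilon$-tester for monotonicity of Boolean functions makes $2^{\Omega(\log^{1/5}N)}$ queries.
\end{theorem}

Monotone Boolean functions are the satisfying assignments of $\bigwedge_{u\prec v}(\neg x_u\vee x_v)$, so this is also a lower bound for a 2CNF property. No Boolean function is at distance more than $1/2$ from monotone, so the range of $\epsilon$ is essentially the largest possible.

Thresholding the functions of Theorem~\ref{thm:main} gives Boolean functions at distance $\Omega(1/w)$. We restore the distance by passing to a power of the poset and combining the coordinates with a noise-sensitive monotone function. The method follows O'Donnell's hardness amplification~\cite{OD04} and uses Talagrand's random DNF~\cite{Tal96,MO03}.

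\subsubsection{Convexity testing}

\begin{theorem}\label{thm:convex}
There are absolute constants $\epsilon,c>0$ such that, for every sufficiently large $d$ and every $n\ge3$, every $\epsilon$-tester for convexity of functions $F:[n]^d\to\R$ makes at least $2^{d^{c}}$ queries.
\end{theorem}

We first make the order relation of our poset computable by a small circuit, using folded Reed--Solomon codes~\cite{GR08}. Next, we represent its edges by translations of a grid, and encode the allowed translations as the zeros of a quadratic polynomial. This polynomial yields a convex function that is flat along the allowed translations. Convexity of a small perturbation then expresses monotonicity on the poset. Quadratic forms with a single nearly flat direction were used in~\cite{BBB20}. For the related property of submodularity, Palit and Yoshida~\cite{PY26} recently proved an adaptive lower bound of $2^{\Omega(\sqrt d)}$.

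We do not determine the exact complexity of either problem. In particular, Theorem~\ref{thm:convex} does not decide whether the dependence on $d$ must be $2^{\Omega(d)}$.

\subsection{Organization}
Section~\ref{sec:prelims} collects definitions. Theorems~\ref{thm:main}, \ref{thm:boolean}, and~\ref{thm:convex} are proved in Sections~\ref{sec:main}, \ref{sec:boolean}, and~\ref{sec:convex}, respectively.

\section{Notation and Preliminaries}\label{sec:prelims}

We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. A function $f$ on a poset $P$ \emph{violates} a pair $u\prec v$ if $f(u)>f(v)$, and is \emph{monotone} if it violates no pair. A function on a finite subset of $\R^d$ is \emph{convex} if it extends to a convex function on $\R^d$. For this it suffices that every point has a \emph{supporting} affine function, that is, one that equals the given function at that point and exceeds it nowhere.

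A function is \emph{$\epsilon$-far} from a property if it differs from every function with the property on at least an $\epsilon$ fraction of the domain. An \emph{$\epsilon$-tester} accepts functions with the property and rejects $\epsilon$-far functions, each with probability at least $2/3$. It knows the domain, may choose its queries adaptively, and is charged only for queries. The following is standard.

\begin{observation}\label{obs:matching}
If $f$ has $k$ disjoint violated pairs, then it differs from every monotone function on at least $k$ elements. If $f$ is $\epsilon$-far from monotone, then it has disjoint violated pairs covering at least $\epsilon|P|$ elements.
\end{observation}
\begin{proof}
The first part is clear. For the second, take a maximal collection of disjoint violated pairs. Give each covered element the largest value of an uncovered element below it, or $\min f$ if there is none. The result is monotone.
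\end{proof}

We construct posets of special sizes, indexed by a power of two $w$, which is always assumed to be sufficiently large. To obtain exactly $N$ elements, we \emph{pad} as follows. Take the largest $w$ for which the poset $P$ has at most $\sqrt N$ elements, form $\lfloor N/|P|\rfloor$ disjoint copies carrying the same function, and add isolated elements with a fixed value. This preserves monotonicity and changes relative distances by a factor of $1-o(1)$.

\section{Lower Bound for Adaptive Monotonicity Testing}\label{sec:main}

Here we prove Theorem~\ref{thm:main}. We describe the poset, define two distributions of functions on it, bound their distances to monotonicity, and show that they are hard to tell apart.

\subsection{The Poset}\label{sec:poset}

The set of \emph{positions} is $\Pi=[w]\times\F_2^{\log w}$, viewed as $w$ rows of length $w$. The set of \emph{names} is $\cN=\F_2^{2w-7}$, and $D=|\cN|=4^w/128$. A linear map $A:\cN\to(\F_2^{\log w})^w$ assigns to each name $\alpha$ the set $S_\alpha=\{(j,(A\alpha)_j):j\in[w]\}$, which has one position in each row. We fix $A$ so that
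\begin{equation}\label{eq:spread}
\sum_{\beta\in\cN}2^{|S_\alpha\cap S_\beta|}\le 3D\qquad\text{for every }\alpha\in\cN.
\end{equation}
Such a map exists: by linearity the sum does not depend on $\alpha$, and for uniformly random $A$ its expectation is $2^w+(D-1)(1+1/w)^w\le3D$.

Let $\Sigma$ be an alphabet. For each \emph{label} $e=(\alpha,\beta)\in\cN^2$, put $S_e=S_{\alpha+\beta}$, and let $\pi_e$ be a permutation of $\Sigma^w$, to be chosen below. The poset has a \emph{lower} and an \emph{upper} side. Each is a copy of $\cN\times\Sigma^\Pi$ and has $V=D|\Sigma|^{w^2}$ vertices. A lower vertex $(\alpha,x)$ is below an upper vertex $(\beta,y)$ if, for $e=(\alpha,\beta)$,
\[
y|_{S_e}=\pi_e(x|_{S_e})\qquad\text{and}\qquad y|_{\Pi\setminus S_e}=x|_{\Pi\setminus S_e},
\]
where the positions of $S_e$ are listed by row. There are no other relations. We call such a pair an \emph{edge}, and call $(e,x|_{S_e})\in\cN^2\times\Sigma^w$ its \emph{rule}. Every vertex has exactly one neighbor of each name. Thus the edges form a $D$-regular bipartite graph, and the sets $S_e$ of the edges at a vertex are $(S_\beta)_{\beta\in\cN}$.

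A \emph{token} is a pair consisting of a position and a letter. A vertex $v=(\alpha,x)$ has the tokens $\tok(v)=\{(i,x_i):i\in\Pi\}$. When we step from $v$ to $v'$ along an edge with label $e$, in either direction, the \emph{new tokens} of the step are the $w$ tokens of $v'$ at positions in $S_e$. Paths never repeat a vertex.

\begin{definition}\label{def:good}
Consider the $D^2$ paths with one or two edges that start at $v$, and for each of them the set of new tokens of its last step. The vertex $v$ is \emph{generic} if these sets and $\tok(v)$ are pairwise disjoint. For $\ell\le2^{w/8}$, the poset is \emph{$\ell$-good} if the following hold.
\begin{enumerate}
\item[(G1)] At most a $1/100$ fraction of the vertices are not generic.
\item[(G2)] For every set $\Lambda$ of at most $\ell$ letters, there are at most $2^{w/4}$ rules $(e,a)$ for which at least $3w/2$ of the $2w$ entries of $(a,\pi_e(a))$ lie in $\Lambda$.
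\end{enumerate}
\end{definition}

We state the next claim with limited independence, so that it also applies in Section~\ref{sec:convex}.

\begin{claim}\label{clm:generic}
Let $|\Sigma|\ge2^{10w}$. Suppose that the permutations $\pi_e$ are random and $4$-wise independent, and that for all $e$ and $a$, each entry of $\pi_e(a)$ and each entry of $\pi_e^{-1}(a)$ is uniform in $\Sigma$. Then (G1) holds with probability $1-o(1)$.
\end{claim}
\begin{proof}
Fix $v$, and associate $\tok(v)$ with the path of length zero. There are at most $D^4$ pairs of paths to compare. The last label of a path of length one or two from $v$ determines the path. Hence, in each pair, the last label $e$ of a longest path occurs nowhere else in the two paths.

Condition on the permutations of the at most three other labels. This fixes the other token set, and also the argument to which $\pi_e$ or $\pi_e^{-1}$ is applied. The other set has at most one token per position, so the two sets meet with probability at most $w/|\Sigma|$. Therefore $v$ fails to be generic with probability at most $wD^4/|\Sigma|=o(1)$. Now apply Markov's inequality.
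\end{proof}

\begin{lemma}\label{lem:exists}
There is a $2^{w/8}$-good poset with $|\Sigma|=2^{10w}$. It has $2^{\Theta(w^3)}$ elements.
\end{lemma}
\begin{proof}
Choose the $\pi_e$ uniformly and independently. Claim~\ref{clm:generic} gives (G1). Let $\ell=2^{w/8}$ and $k=2^{w/4}$, and fix a set $\Lambda$ of $\ell$ letters. The number of triples $(e,a,b)$ for which at least $3w/2$ entries of $(a,b)$ lie in $\Lambda$ is at most
\[
D^2\cdot4^w\cdot\ell^{3w/2}\cdot|\Sigma|^{w/2}\le|\Sigma|^{0.6w}.
\]
Any $k$ distinct triples all satisfy $\pi_e(a)=b$ with probability at most $(|\Sigma|^w-k)^{-k}\le(2|\Sigma|^{-w})^k$. By a union bound over $\Lambda$ and the triples, (G2) fails with probability at most $|\Sigma|^{\ell}(2|\Sigma|^{-0.4w})^k=o(1)$.
\end{proof}

\subsection{The Hard Distributions}

Fix an $\ell$-good poset. Give every token an independent uniform \emph{color} in $\{0,1\}$, and let $h(v)$ be the number of tokens of $v$ with color $1$. Define
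\[
\lev(v)=\begin{cases}h(v)-(w^2+w)/2&\text{if $v$ is lower,}\\ h(v)-(w^2-w)/2&\text{if $v$ is upper.}\end{cases}
\]
An edge with label $e$ is \emph{open at} its lower endpoint if the tokens of that endpoint on $S_e$ all have color $1$. It is open at its upper endpoint if the tokens of that endpoint on $S_e$ all have color $0$. It is \emph{tight} if it is open at both. Tightness depends only on the rule of the edge, so we also speak of tight rules. For an edge $v\prec v'$, we have
\begin{equation}\label{eq:level}
\lev(v')=\lev(v)\ \text{ if the edge is tight},\qquad \lev(v')\ge\lev(v)+1\ \text{ otherwise}.
\end{equation}

A vertex is \emph{active} if it is generic and at most $2^{w-1}$ edges are open at it. Note that the colors of $\tok(v)$ determine whether $v$ is active. The \emph{blocks} are the connected components of the graph formed by the active vertices and the tight edges between them.

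\paragraph{The distributions $\cD_0$ and $\cD_1$.}
Sample the colors. Set $\bit(v)=0$ for inactive lower vertices and $\bit(v)=1$ for inactive upper vertices. For each block $B$, sample an independent uniform bit $c_B$.
\begin{itemize}
\item \textbf{Distribution} $\cD_0$: set $\bit(v)=c_B$ for all $v\in B$. Thus $B$ is a $00$-block or a $11$-block.
\item \textbf{Distribution} $\cD_1$: set $\bit(v)=c_B$ for the lower vertices of $B$, and $\bit(v)=1-c_B$ for its upper vertices. Thus $B$ is a $01$-block or a $10$-block.
\end{itemize}
In both cases, $f(v)$ is $2\,\lev(v)+\bit(v)$, truncated to the interval $[-2w,2w+1]$. The range therefore has $4w+2$ values.

\begin{lemma}\label{lem:distance}
Every function sampled from $\cD_0$ is monotone. A function sampled from $\cD_1$ is $2^{-12}$-far from monotone with probability at least $2^{-11}$.
\end{lemma}
\begin{proof}
By~\eqref{eq:level}, an edge can be violated only if it is tight, its lower bit is $1$, and its upper bit is $0$. Its endpoints are then active and lie in one block. This cannot happen in $\cD_0$.

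Now consider $\cD_1$. By (G1), at least $0.98VD$ edges have two generic endpoints. Fix such an edge $v\prec v'$, with position set $S$. It is tight with probability $4^{-w}$. Condition on this event, and consider the following three estimates.
\begin{itemize}
\item By~\eqref{eq:spread}, the expected number of edges open at $v$ is $\sum_\beta2^{-|S_\beta\setminus S|}\le3D2^{-w}$. By Markov's inequality, $v$ is inactive with probability at most $6/128$.
\item Since $v$ is generic, the new tokens of any other step from $v$ avoid $\tok(v)\cup\tok(v')$. So $v$ lies on another tight edge with probability at most $3D2^{-w}\cdot2^{-w}=3/128$.
\item The variable $\lev(v)$ has mean $0$ and variance $(w^2-w)/4$. So $|\lev(v)|>w$ with probability at most $1/4$.
\end{itemize}
The first two estimates also hold for $v'$. Hence, with probability at least $1-18/128-1/4>1/2$, the set $\{v,v'\}$ is a block whose values are not affected by truncation. In that case the edge is violated with probability $1/2$.

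The expected number of violated two-vertex blocks is thus at least $0.98VD4^{-w}/4\ge2^{-10}V$. Their number never exceeds $V$, so it is at least $2^{-11}V$ with probability at least $2^{-11}$. The poset has $2V$ elements, and Observation~\ref{obs:matching} completes the proof.
\end{proof}

\subsection{Indistinguishability}

\begin{lemma}\label{lem:indist}
For every deterministic adaptive algorithm making $T\le\ell/w^2$ queries, the distributions of its answers under $\cD_0$ and $\cD_1$ are at total variation distance at most $12\cdot2^{-w/4}$.
\end{lemma}
\begin{proof}
We may assume that no query is repeated. Define $\cD_*$ in the same way as $\cD_0$, except that every active vertex receives its own independent uniform bit. A \emph{collision} occurs if two queries lie in the same block. Given the colors, each sequence of answers without a collision has the same probability under $\cD_0$, $\cD_1$, and $\cD_*$. It is therefore enough to show that under $\cD_*$ a collision has probability at most $6\cdot2^{-w/4}$.

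In $\cD_*$, we may draw a bit for every vertex in advance, to be used if the vertex is active. Fix these bits. The answer to a query $v$ now depends only on the colors of $\tok(v)$. So we may regard the algorithm as a decision tree that reads the colors of all tokens of its queries, one at a time. It reads at most $Tw^2\le\ell$ tokens, and at every moment the unread colors are independent and uniform.

A rule $(e,a)$ has $w$ tokens given by $a$ and $w$ tokens given by $\pi_e(a)$, all at positions in $S_e$. If these are not distinct, the rule cannot be tight, and we ignore it. Otherwise, we say that it becomes \emph{exposed} when $3w/2$ of its tokens have been read.

\begin{claim}\label{clm:exposed}
The probability that some exposed rule is tight is at most $2^{-w/4}$.
\end{claim}
\begin{proof}
At the moment that a rule becomes exposed, exactly $w/2$ of its tokens are unread. Hence, for each rule, $\Pr[\text{exposed and tight}]\le2^{-w/2}\Pr[\text{exposed}]$. By (G2), applied to the letters of the tokens read, every execution exposes at most $2^{w/4}$ rules. Summing over the rules proves the claim.
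\end{proof}

Next, condition on a complete execution, and let $R$ be the set of tokens read. Fix a queried vertex $v_0$. For a path $v_0,\dots,v_i$, put $R_j=R\cup\tok(v_0)\cup\dots\cup\tok(v_j)$. Then $R_0=R$ and $|R_j|\le\ell+jw$. The step from $v_j$ to $v_{j+1}$ is \emph{fresh} if its new tokens avoid $R_j$, and the path is fresh if all its steps are. Freshness does not depend on the unread colors. The path is \emph{live} if its vertices are active and its edges are tight. This event is determined by the colors of $R_i$.

\begin{claim}\label{clm:branching}
The expected number of live fresh paths of length $i$ from $v_0$ is at most $2^{-i}$.
\end{claim}
\begin{proof}
Fix a fresh path of length $i$, and colors on $R_i$ that make it live. At most $2^{w-1}$ edges are open at $v_i$. Each of them that gives a fresh step is tight with conditional probability $2^{-w}$. So the path has at most $1/2$ live fresh extensions in expectation. The claim follows by induction.
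\end{proof}

\begin{claim}\label{clm:collision}
The probability that no exposed rule is tight and $v_0$ shares a block with another query is at most $5\ell\,2^{-w/2}$.
\end{claim}
\begin{proof}
In this event there is a live path from $v_0$ to another query, and in particular $v_0$ is generic. The new tokens of the last step of the path lie in $R$, so the path is not fresh. Consider its first step that is not fresh.

Suppose that this is the step leaving $v_0$. Since $v_0$ is generic, at most $\ell$ steps from $v_0$ have a new token in $R$. If the rule of such a step is not exposed, then more than $w/2$ of its tokens are unread, and it is tight with probability at most $2^{-w/2}$. This case has probability at most $\ell\,2^{-w/2}$.

Otherwise, it is the step from $v_{i+1}$ to $v_{i+2}$ for some $i\ge0$. Fix a fresh path $v_0,\dots,v_i$ and colors on $R_i$ that make it live. Call a neighbor $v_{i+1}$ of $v_i$ \emph{risky} if the step to it is fresh, but the following step to some $v_{i+2}\ne v_i$ is not. Since $v_i$ is generic, these two steps have disjoint sets of new tokens. So the new tokens of the second step meet $R_i$ itself. Again by genericity, different two-step paths from $v_i$ have disjoint sets of new tokens in their second step. Hence there are at most $|R_i|\le\ell+iw$ risky neighbors.

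The step to a risky neighbor is fresh, so its edge is tight with conditional probability at most $2^{-w}$. By Claim~\ref{clm:branching}, the second case has probability at most
\[
\sum_{i\ge0}2^{-i}(\ell+iw)2^{-w}=(2\ell+2w)2^{-w}\le4\ell\,2^{-w}.\qedhere
\]
\end{proof}

Sum the bound of Claim~\ref{clm:collision} over the $T\le\ell$ queries, average over executions, and add the bound of Claim~\ref{clm:exposed}. As $\ell\le2^{w/8}$, a collision has probability at most $5\ell^22^{-w/2}+2^{-w/4}\le6\cdot2^{-w/4}$.
\end{proof}

\begin{lemma}\label{lem:lower}
On an $\ell$-good poset, every $2^{-12}$-tester for monotonicity of functions with range $\{-2w,\dots,2w+1\}$ makes $\Omega(\ell/w^2)$ queries.
\end{lemma}
\begin{proof}
Repeat the tester a constant number of times to reduce its error to $2^{-13}$. By Lemma~\ref{lem:distance}, it then rejects with probability at most $2^{-13}$ under $\cD_0$, and at least $2^{-12}$ under $\cD_1$. Some fixing of its random choices preserves this gap. By Lemma~\ref{lem:indist}, the repeated tester makes more than $\ell/w^2$ queries.
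\end{proof}

Lemmas~\ref{lem:exists} and~\ref{lem:lower} give a lower bound of $2^{\Omega(w)}$ on a poset with $2^{\Theta(w^3)}$ elements. Theorem~\ref{thm:main} follows by padding.

\section{Lower Bound for Boolean Functions}\label{sec:boolean}

We now prove Theorem~\ref{thm:boolean}. Let $g:\{0,1\}^M\to\{0,1\}$ be monotone. Leave each variable free with probability $\gamma$, independently, and set the others uniformly at random. Let $p$ be the mean of the restricted function, and define
\[
\delta_\gamma(g)=\E[\min(p,1-p)].
\]
Freeing further variables replaces $p$ by a conditional expectation. So, by concavity, $\delta_\gamma(g)$ is nondecreasing in $\gamma$.

For a poset $P$, let $P^\pm$ be the disjoint union of $P$ and a copy of $P$ with the order reversed. Extend $f:P\to\{0,1\}$ to $P^\pm$ by using $1-f$ on the reversed copy. On the product poset $(P^\pm)^M$, define $F(v_1,\dots,v_M)=g(f(v_1),\dots,f(v_M))$.

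\begin{lemma}\label{lem:compose}
If $f$ is monotone, then so is $F$. If $f$ has disjoint violated pairs covering at least a $\gamma$ fraction of $P$, then $F$ is $\delta_\gamma(g)$-far from monotone.
\end{lemma}
\begin{proof}
The first part is immediate. For the second, we may assume that the fraction is exactly $\gamma$. The pairs and their reversed copies are violated and cover a $\gamma$ fraction of $P^\pm$. The extended function $f$ is balanced on $P^\pm$, and hence also on the uncovered elements.

Partition $(P^\pm)^M$ into Boolean cubes, in which each coordinate is either a fixed uncovered element or ranges over one of the pairs. On each cube, $F$ is nonincreasing. Its mean on the cube of a uniformly random point is distributed as $p$ above. Let $F'$ be a monotone Boolean function with mean $p'$ on this cube. By Harris's inequality~\cite{Har60}, a nonincreasing and a nondecreasing function on a uniform cube satisfy $\E[FF']\le pp'$. So, on this cube,
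\[
\Pr[F\ne F']\ge p(1-p')+(1-p)p'\ge\min(p,1-p).
\]
Averaging over the cubes proves the lemma.
\end{proof}

The following facts on noise sensitivity are known (see~\cite{Tal96,MO03,OD04}). We include their short proofs.

\begin{lemma}\label{lem:noise}
\begin{enumerate}
\item[(a)] There is a constant $c_0>0$ such that, for every large integer $m$, some monotone $g$ on $m^2$ variables has $\delta_{1/m}(g)\ge c_0$.
\item[(b)] For all $\gamma\in(0,1]$ and $\epsilon<1/2$, some monotone $g$ has $\delta_\gamma(g)>\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $z,z'$ be independent uniform completions of the same random restriction.

(a) We have $\delta_{1/m}(g)\ge\E[p(1-p)]=\Pr[g(z)=1,\ g(z')=0]$. By Chebyshev's inequality, with probability at least $1/2$ both strings have weight within $m^2/2\pm2m$, and at least $m/8$ indices have $z_i=1$ and $z'_i=0$. Fix such $z,z'$.

Let $g$ be the OR of $2^m$ independent terms, each the AND of $m$ independently and uniformly chosen variables. Each of $z,z'$ satisfies a given term with probability $\Theta(2^{-m})$. If $z$ satisfies the term, then $z'$ fails it with probability at least $1-(1-\frac1{8m})^m=\Omega(1)$. So with probability $2^m\cdot\Omega(2^{-m})\cdot(1-O(2^{-m}))^{2^m}=\Omega(1)$, one term is satisfied by $z$ only and all other terms by neither string. Averaging gives the required $g$.

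(b) In $\pm1$ notation, $z_i$ and $z'_i$ have correlation $\rho_0=1-\gamma$. The majority of $a,b,c$ is $(a+b+c-abc)/2$. So for the recursive majority $g$ of depth $j$, the correlation $\rho_j$ of $g(z)$ and $g(z')$ satisfies $\rho_{j+1}=(3\rho_j+\rho_j^3)/4$, and tends to $0$. Since $\E[(2p-1)^2]=\rho_j$, we get $\delta_\gamma(g)\ge(1-\sqrt{\rho_j})/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
Let $P$ be the poset of Lemma~\ref{lem:exists}, and let $f$ have the range of size $r=4w+2$ from Lemma~\ref{lem:lower}. Take one disjoint copy of $P$ for each value $\theta$, and place the indicator of $f\ge\theta$ on it. Every pair violated by $f$ is violated in some copy. So if $f$ is $2^{-12}$-far from monotone, then disjoint violated pairs cover a $1/m$ fraction of the new poset, where $m=2^{12}r$.

Apply Lemma~\ref{lem:compose} with the function of Lemma~\ref{lem:noise}(a) to reach distance $c_0$. By Observation~\ref{obs:matching}, we can apply it again, with the function of Lemma~\ref{lem:noise}(b) for $\gamma=c_0$. This reaches a constant distance greater than $\epsilon$. All three steps preserve monotonicity.

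For constant $\epsilon$, the final poset has $2^{\Theta(w^5)}$ elements, and one query to the final function costs $O(w^2)$ queries to $f$. By Lemma~\ref{lem:lower}, testing it takes $2^{\Omega(w)}$ queries. Padding completes the proof.
\end{proof}

\section{Lower Bound for Adaptive Convexity Testing}\label{sec:convex}

We prove Theorem~\ref{thm:convex} in three steps. The last two apply to any poset of height two whose order relation has a small circuit.

\subsection{A Hard Poset with a Small Circuit}

\begin{lemma}\label{lem:succinct}
There is an $\ell$-good poset with $\ell=2^{\Omega(w/\log w)}$ whose sides are copies of $\{0,1\}^{m}$, where $m=\poly(w)$, and whose edges are recognized by a circuit of size $\poly(w)$.
\end{lemma}
\begin{proof}
Let $Q=4w^2$, let $\omega$ generate $\F_Q^*$, and put $\Sigma=\F_Q^w$ and $k=w(w+1)$. Encode a polynomial $\phi\in\F_Q[X]$ of degree less than $k$ by the letters
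\[
\big(\phi(\omega^{iw}),\dots,\phi(\omega^{iw+w-1})\big)\in\Sigma,\qquad i=0,1,\dots,2w.
\]
Any $w+1$ of these letters can be prescribed arbitrarily, and they determine $\phi$. Identify $\Sigma$ with a field and the labels with distinct elements of it. Let $r$ be a random polynomial of degree at most $3$ over this field. Define $\pi_e(a)=b$ if $(r(e),a,b)$ is the encoding of a polynomial.

Each $\pi_e$ is a permutation. For fixed $a$, each entry of $b$ is a bijective function of $r(e)$, and the same holds with $a$ and $b$ exchanged. So Claim~\ref{clm:generic} applies, and we can fix a nonconstant $r$ for which (G1) holds. Recognizing an edge requires only evaluating $r$ and fixed linear maps, which gives the circuit.

Each $\phi$ corresponds to at most three rules. Put $s=\lfloor w/(5\log Q)\rfloor$ and $\ell=\lfloor2^{s/4}\rfloor$, and let $\Lambda$ be a set of at most $\ell$ letters. Since $3Q^s\le2^{w/4}$, property (G2) follows if at most $Q^s$ polynomials have $3w/2$ of their last $2w$ letters in $\Lambda$. We show this by the argument of Guruswami and Rudra~\cite{GR08}.

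Consider the at most $2k\ell$ points $(\omega^{iw+j},y_j,\dots,y_{j+s-1})$, where $i\in[2w]$, $0\le j\le w-s$, and $(y_0,\dots,y_{w-1})\in\Lambda$. We seek a nonzero polynomial $G(X,Y_1,\dots,Y_s)$ that vanishes with multiplicity $w$ at all of them and has $(1,k,\dots,k)$-weighted degree less than $\Delta=1.4w^3$. There are at least $\Delta^{s+1}/((s+1)!\,k^s)$ available monomials and at most $2k\ell(w+s)^{s+1}/(s+1)!$ linear conditions. Since $\Delta/(k(w+s))$ tends to $1.4>2^{1/4}$, such a $G$ exists.

For each $\phi$ in question, $G(X,\phi(X),\phi(\omega X),\dots,\phi(\omega^{s-1}X))$ has degree less than $\Delta$. It has at least $(3w/2)(w-s+1)w>\Delta$ zeros, counted with multiplicity, so it vanishes identically. The polynomial $E=X^{Q-1}-\omega$ is irreducible over $\F_Q$~\cite{GR08}. After dividing $G$ by a power of $E$, we may assume that $G$ is nonzero modulo $E$. In the field $\F_Q[X]/(E)$ we have $\phi(\omega X)=\phi(X)^Q$. Hence $\phi$ is a root of $G(X,Y,Y^Q,\dots,Y^{Q^{s-1}})$. This polynomial in $Y$ is nonzero and has degree less than $Q^s$, because $G$ has degree less than $\Delta/k<Q$ in each $Y_j$. Distinct $\phi$ are distinct modulo $E$, so there are at most $Q^s$ of them.
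\end{proof}

\subsection{From Edges to Translations}

Fix the poset $P$ of Lemma~\ref{lem:succinct}. By rescaling, we may assume that functions on $P$ take values in $[0,1]$. A random element of a finite set $\Omega$ is \emph{$C$-smooth} if it takes each value with probability at most $C/|\Omega|$.

\begin{lemma}\label{lem:translations}
There are integers $p,q=\poly(w)$, and a polynomial $\Psi$ of degree at most $2$ with nonnegative integer values on $\{0,1\}^p$, with the following property. Let $U=\{u\in\{0,1\}^p:\Psi(u)=0\}$. To every $f:P\to[0,1]$ one can associate functions $g_0,g_1:\Z_q^p\to[-3p,3p]$, each of whose values is computable with at most one query to $f$, such that:
\begin{enumerate}
\item[(a)] If $f$ is monotone, then $g_0(z)\le g_1(z+u)$ for all $z\in\Z_q^p$ and $u\in U$.
\item[(b)] If $f$ is $2^{-12}$-far from monotone, then there is a random pair $(z,u)\in\Z_q^p\times U$ that always satisfies $g_0(z)>g_1(z+u)$, and for which each of $z-u$, $z$, and $z+u$ is $O(1)$-smooth.
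\end{enumerate}
\end{lemma}

A point of $\Z_q^p$ will represent a vertex when it satisfies a unique term from a fixed family, as in the constructions of~\cite{BB16,CWX17}.

\begin{proof}
Let $q=2m+1$, and choose $m'\ge m$ with $q^m/16<2^{m'}\le q^m/8$. Replace $P$ by $2^{m'-m}$ disjoint copies carrying the same function, so that each side is $\F_2^{m'}$. Let $k$ be a power of two with $mq\le k<2mq$.

\paragraph{Tables and terms.}
The $p$ coordinates form two \emph{tables} and a \emph{work area}. A table has $m$ rows of $k$ \emph{cells}, and a cell consists of $q-1$ coordinates. The \emph{value} of a cell is the sum of its coordinates modulo $q$. Adding a nonzero $0/1$ vector to a cell always changes its value.

A linear map $\F_2^{m'}\to(\F_2^{\log k})^m$ assigns to each $\sigma$ a \emph{term} $C_\sigma$, consisting of one cell in each row. A table \emph{satisfies} $\sigma$ if all cells of $C_\sigma$ have value $0$. We fix the map so that
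\begin{equation}\label{eq:unique}
\sum_{\sigma'\ne\sigma}q^{-|C_{\sigma'}\setminus C_\sigma|}\le\frac38\qquad\text{for every }\sigma.
\end{equation}
This is possible because the sum does not depend on $\sigma$, and its expectation for a random map is at most $2^{m'}(1/k+1/q)^m\le(1+q/k)^m/8\le3/8$.

\paragraph{The set $U$.}
Take a $\poly(w)$-size circuit of NAND gates whose inputs are $\sigma,\tau\in\F_2^{m'}$ and a $0/1$ vector on the two tables. It checks that the lower vertex $\sigma$ is below the upper vertex $\tau$, and that the cells containing a $1$ are exactly $C_\sigma$ in the first table and $C_\tau$ in the second. The work area has a coordinate for each bit of $\sigma$, each bit of $\tau$, and each gate. Let $U$ be the set of accepting computations.

For a gate with inputs $a,b$ and output $c$, the polynomial $ab+(3-2a-2b)(1-c)$ is nonnegative on bits, and vanishes exactly when the gate is correct. Let $\Psi$ be the sum of these polynomials and of $1-c_{\mathrm{out}}$, where $c_{\mathrm{out}}$ is the output of the circuit.

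\paragraph{The functions.}
Let $\pot(z)$ be the number of cells of value $0$ in the first table, minus the number in the second. Define
\[
g_0(z)=\pot(z)+f_0(z),\qquad g_1(z)=\pot(z)+2m+f_1(z).
\]
Here $f_0(z)$ is the value of $f$ at the lower vertex $\sigma$ if the first table satisfies exactly one $\sigma$, and is $0$ otherwise. Similarly, $f_1(z)$ is the value of $f$ at the upper vertex $\tau$ if the second table satisfies exactly one $\tau$, and is $1$ otherwise.

Let $u\in U$ correspond to the edge $(\sigma,\tau)$. Adding $u$ changes the values of exactly $m$ cells in each table. Hence $\pot(z+u)+2m\ge\pot(z)$, and equality holds exactly when
\begin{equation}\label{eq:read}
\text{the first table of $z$ satisfies $\sigma$, and the second table of $z+u$ satisfies $\tau$.}
\end{equation}
If the inequality is strict, then $g_0(z)\le g_1(z+u)$, as $f_0$ and $f_1$ take values in $[0,1]$. If~\eqref{eq:read} holds, then $f_0(z)\le f(\sigma)$ and $f(\tau)\le f_1(z+u)$. This proves (a).

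\paragraph{Far inputs.}
By Observation~\ref{obs:matching}, there is a set $\mathcal M$ of $\Omega(q^m)$ disjoint violated edges. Choose $(\sigma,\tau)\in\mathcal M$ uniformly. Choose a corresponding $u\in U$ so that the numbers of ones in its $2m$ nonzero cells are independent and uniform in $[q-1]$. Then choose $z$ uniformly subject to~\eqref{eq:read}. Let $\mathcal E$ be the event that neither table in~\eqref{eq:read} satisfies a further term. By~\eqref{eq:unique}, $\Pr[\mathcal E]\ge1/4$. On $\mathcal E$, we have $g_0(z)-g_1(z+u)=f(\sigma)-f(\tau)>0$.

Fix $(\sigma,\tau)$ and $t\in\{-1,0,1\}$. The point $z+tu$ is uniform given the values of the $2m$ cells. These values are the numbers of ones in $u$, multiplied by $t$ in the first table and by $t-1$ in the second. Since $q$ is odd, a nonzero multiplier gives independent uniform nonzero values. As $(q/(q-1))^{2m}\le3$, the point $z-u$ is $3$-smooth, while $z$ and $z+u$ are $3q^m$-smooth.

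On $\mathcal E$, each of $z$ and $z+u$ determines the edge $(\sigma,\tau)\in\mathcal M$. So when the edge is random, the probability that $\mathcal E$ holds and $z$ takes a given value is at most $3q^mq^{-p}/|\mathcal M|=O(q^{-p})$, and likewise for $z+u$. Conditioning on $\mathcal E$ proves (b).
\end{proof}

\subsection{From Translations to Convexity}

\begin{lemma}\label{lem:convex}
Let $K=(pq)^4$, $d\ge1+pK$, and $n\ge3$. To every $f:P\to[0,1]$ one can associate $F:[n]^d\to\R$, each of whose values is computable with at most one query to $f$, such that the following holds. If $f$ is monotone, then $F$ is convex. If $f$ is $2^{-12}$-far from monotone, then $F$ is $\Omega(1)$-far from convex.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:translations}, and regard $g_0,g_1$ as periodic functions on $\Z^p$. Write
\[
\Phi(u)=\Psi(u)+\kappa\sum_iu_i(u_i-1)=H(u)+\lambda(u)+c,
\]
where $H$ is a quadratic form, $\lambda$ is linear, and $c$ is a constant. For $u\in\Z^p\setminus\{0,1\}^p$, the sum $\sum_iu_i(u_i-1)$ is at least $\max(2,(\|u\|^2-p)/2)$. Hence we can fix $\kappa$ so large that $H(u)\ge\|u\|^2$ for all $u$, and $\Phi\ge1$ on $\Z^p\setminus U$. On $U$ we have $\Phi=0$.

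Let $\eta=1/(12p)$, so that $|\eta g_0|,|\eta g_1|\le1/4$. On $\{-1,0,1\}\times[nK]^p$, define
\begin{align*}
F^*(-1,z)&=H(z)-\lambda(z)+c,\\
F^*(0,z)&=H(z)+\eta g_0(z),\\
F^*(1,z)&=H(z)+\lambda(z)+c+2\eta g_1(z).
\end{align*}
Write a point of $[n]^d$ as $(j,x)$, with $j\in[n]$. Fix $p$ disjoint groups of $K$ coordinates of $x$, and let $\zeta(x)\in[nK]^p$ list their sums. Let $\bar\jmath$ be the integer congruent to $2$ modulo $3$ that is nearest to $j$. For a large number $B$, define
\[
F(j,x)=F^*(j-\bar\jmath,\zeta(x))+B\,(2\bar\jmath j-\bar\jmath^{\,2}).
\]

For each $z$, the function $a_z(t,z')=H(z')-H(z'-z)+t\lambda(z)+(1+t)\eta g_0(z)$ is affine in $(t,z')$. Direct substitution gives, for integer vectors $u$,
\begin{equation}\label{eq:gaps}
\begin{aligned}
(F^*-a_z)(-1,z-u)&=\Phi(u),\\
(F^*-a_z)(0,z+u)&=H(u)+\eta\,(g_0(z+u)-g_0(z)),\\
(F^*-a_z)(1,z+u)&=\Phi(u)+2\eta\,(g_1(z+u)-g_0(z)).
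\end{aligned}
\end{equation}

\paragraph{Monotone inputs.}
All three expressions in~\eqref{eq:gaps} are nonnegative. For the last one, use Lemma~\ref{lem:translations}(a) if $u\in U$, and $\Phi(u)\ge1$ otherwise. So $a_z$ supports $F^*$ at $(0,z)$.

Within the layer $t=1$, the affine function $z'\mapsto H(z')-H(z'-z)+\lambda(z')+c+2\eta g_1(z)$ supports $F^*$ at $z$, since $H(z'-z)\ge1$ for $z'\ne z$. Subtracting a large multiple of $1-t$ makes it supporting on the whole domain. The layer $t=-1$ is handled in the same way.

These supporting functions have coefficients that are bounded independently of $f$. Among the lines $j\mapsto2ij-i^2$ with $i\equiv2\pmod3$, the one with $i=\bar\jmath$ is strictly highest at the integer $j$. So for large $B$, independent of $f$, we obtain a supporting function of $F$ at $(j,x)$ as follows. Take the supporting function of $F^*$ at $(j-\bar\jmath,\zeta(x))$, compose it with the affine map $(j',x')\mapsto(j'-\bar\jmath,\zeta(x'))$, and add $B(2\bar\jmath j'-\bar\jmath^{\,2})$. Thus $F$ is convex.

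\paragraph{Far inputs.}
Define a distribution $\nu$ on pairs $(y,i)\in[n]^K\times[K]$ by taking $i$ uniform, $y_i$ uniform in $\{2,\dots,n-1\}$, and the other entries of $y$ uniform in $[n]$. Let $\mathbf e_i$ be the $i$-th unit vector. We need two estimates.
\begin{itemize}
\item For $t\in\{-1,0,1\}$, the density of $y+t\mathbf e_i$ with respect to the uniform distribution is an average of $K$ independent variables with mean $1$ and values in $[0,3]$. So $y+t\mathbf e_i$ is within total variation distance $K^{-1/2}$ of uniform.
\item A uniform element of $[n]$, reduced modulo $q$, has nontrivial Fourier coefficients of modulus $1-\Omega(q^{-2})$, as one sees by pairing consecutive integers. So the sum of $K$ independent such elements takes each residue with probability at least $(1-\frac1{2p})/q$.
\end{itemize}

Sample $(z,u)$ as in Lemma~\ref{lem:translations}(b). Independently for each group $r\in[p]$, sample $(y,i)$ from $\nu$, conditioned on the sum of $y$ being $z_r$ modulo $q$. On this group, set $x=y$ and $v=u_r\mathbf e_i$. Outside the groups, let $x$ be uniform and $v=0$. Finally, choose $j\equiv2\pmod3$ uniformly with $2\le j\le n-1$. There are at least $n/5$ choices of $j$.

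We have $\zeta(x)\equiv z\pmod q$ and $\zeta(v)=u$. By~\eqref{eq:gaps},
\[
F(j-1,x-v)+F(j+1,x+v)-2F(j,x)=2\eta\,(g_1(z+u)-g_0(z))<0.
\]
So if $F$ agrees with a convex function outside a set $W$, then $W$ always contains one of these three points.

Fix $t\in\{-1,0,1\}$ and condition on $(z,u)$. Conditioning on an event of probability at least $1/(2q)$ increases total variation distance by a factor of at most $4q$. Hence $x+tv$ is within distance $4pq/\sqrt K=o(1)$ of the uniform distribution on $\{x':\zeta(x')\equiv z+tu\}$. This set has density at least $q^{-p}/2$. Since $z+tu$ is $O(1)$-smooth and $j+t$ is $5$-smooth, we get
\[
\Pr[(j+t,x+tv)\in W]\le O(|W|/n^d)+o(1).
\]
The three probabilities sum to at least $1$, so $|W|=\Omega(n^d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $w$ be the largest power of two with $1+pK\le d$, so that $w=d^{\Omega(1)}$. Let $\epsilon$ be the constant distance given by Lemma~\ref{lem:convex}. An $\epsilon$-tester for convexity on $[n]^d$ yields a $2^{-12}$-tester for monotonicity on the poset of Lemma~\ref{lem:succinct}, with no more queries. By Lemma~\ref{lem:lower}, it makes $2^{\Omega(w/\log w)}=2^{d^{\Omega(1)}}$ queries.
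\end{proof}

\end{document}
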